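\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{\bf Subproduct systems, nilpotent Lie algebras and the sharpness of the Golod--Shafarevich inequality for finite $p$-groups}
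\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}

Let $G$ be a nontrivial finite $p$-group, and let $d(G)$ and $r(G)$ be the numbers of generators and of relations in a minimal pro-$p$ presentation of $G$. The Golod--Shafarevich inequality states that
\[
r(G) > d(G)^2/4 .
\]
We show that this inequality cannot be improved, even by one relation, at any value $d \geq 32$ of $d(G)$. For such $d$ our results are the following.
\begin{enumerate}
\item For all but finitely many primes $p$ there is a finite $p$-group with $d$ generators and $\lfloor d^2/4\rfloor+1$ relations.
\item In characteristic zero, the Lie algebra with $d$ generators and $r$ generic quadratic relations is finite dimensional if and only if $r>d^2/4$.
\item If $r>d^2/4$, then a random pro-$p$ group with $d$ generators and $r$ relations is finite with probability $1-O_d(1/p)$.
\end{enumerate}
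The construction can be described in the language of \emph{subproduct systems}. We deform a product system over $\mb{N}^2$, impose one more relation, and study three different limits of the resulting family.

\section*{Introduction}

\subsection*{Motivation: how many relations does a finite $p$-group need?}

For a finite $p$-group $G \neq 1$, put $d(G)=\dim H^1(G,\mb{F}_p)$ and $r(G)=\dim H^2(G,\mb{F}_p)$. These are the least numbers of generators and of relations needed to present $G$ as a pro-$p$ group. In 1964, Golod and Shafarevich \cite{GS} solved the class field tower problem by bounding $r(G)$ from below by a quadratic function of $d(G)$. In the form given to it by Gasch\"utz, Roquette and Vinberg (see the survey \cite{Ershov}), their bound reads
\[
r(G) \geq \lfloor d(G)^2/4 \rfloor +1 .
\]

This raises an obvious question: \emph{is the bound attained?} Kostrikin \cite{Kos} constructed finite $p$-groups with about $d^2/3$ relations. Wisliceny \cite{Wis81} constructed finite $p$-groups and nilpotent Lie algebras with about $d^2/4+d/2$ relations, so the constant $1/4$ is the correct one. Groups with few generators were investigated in \cite{HN,NSW}. To our knowledge, every earlier construction for general $d$ exceeds the bound by a term that grows linearly with $d$.

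There is a parallel line of work on associative algebras, by Anick \cite{Anick}, Wisliceny \cite{Wis90} and Iyudu--Shkarin \cite{IS}. In the last of these papers the number of relations is brought down to the first integer above $(d^2+d)/4$. However, an associative example does not give a group or a Lie algebra with the same number of relations.

Our main result closes the gap for groups.

\begin{maintheorem}\label{thm:A}
Let $d\geq 32$. For all but finitely many primes $p$ there exists a finite $p$-group $G$ with $d(G)=d$ and $r(G)=\lfloor d^2/4\rfloor+1$.
\end{maintheorem}

In fact, for large $p$ most presentations of this size define finite groups (Theorem \ref{thm:random}). Both statements are derived from the following theorem on Lie algebras. Given a tuple $\rho=(\rho_1,\ldots,\rho_r)$ of linear combinations of the brackets $[x_i,x_j]$, we write $L(\rho)$ for the graded Lie algebra with generators $x_1,\ldots,x_d$ and relations $\rho$.

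\begin{maintheorem}\label{thm:B}
Let $d\geq 32$ and $r=\lfloor d^2/4\rfloor+1$. There exist $N\in\mb{N}$ and a nonzero integer polynomial $\Pi$ in the coefficients of $\rho=(\rho_1,\ldots,\rho_r)$ such that, over any field,
\[
\Pi(\rho)\neq 0 \quad \Longrightarrow \quad L(\rho)_N=0 .
\]
\end{maintheorem}

\subsection*{The role of product systems and subproduct systems}

Our problem can be stated in the language of Shalit's thesis \cite{Shalit} (see also Shalit--Solel \cite{SS}). There, a system of homogeneous relations is traded for a subproduct system, that is, a family of spaces with
\[
X(m+n)\subseteq X(m)\otimes X(n) .
\]
Quadratic relations correspond to the \emph{maximal} subproduct systems with prescribed fibers $X(1)$ and $X(2)$. We borrow from that work the observation that two commuting families combine into a two-parameter product system, with no compatibility condition to satisfy. One step of our proof also resembles an argument there: further commutation rules allow a product to be reordered in two ways, and comparing the results gives an obstruction. In \cite[Section 10.3]{Shalit} this is what prevents three commuting completely positive maps from having a minimal dilation.

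The connection with our problem is a count. A product system over $\mb{N}^2$, with $\lceil d/2\rceil$ generators in one direction and $\lfloor d/2\rfloor$ in the other, has exactly $\lfloor d^2/4\rfloor$ commutation relations. We may therefore add a single relation, and it must collapse both directions. We deform the commutation rule so that each direction acts on the other by derivations, which spread the additional relation to all degrees. Then we let the deformation parameter tend to zero. A limit of maximal subproduct systems keeps their dimensions, but it need not be maximal: it remembers the obstructions that came from reordering. We show that it remembers enough of them.

\subsection*{Overview of the paper}

Section \ref{sec:limits} translates the problem to subproduct systems and defines the limits that we need. From then on we compute on the side of Lie algebras, and no theorem on dilations is used. In Section \ref{sec:prime} we show that an infinite dimensional Lie algebra with derivations has one of two kinds of quotient. In Section \ref{sec:collapse} we construct $k-1$ derivations of a free Lie algebra of rank $k$ that rule out both kinds. In Section \ref{sec:gluing} two copies of this construction are joined, and Theorem \ref{thm:B} is proved. Groups are treated in Section \ref{sec:groups}.

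Our method has two limitations. It does not cover $d<32$, and some restriction on $d$ is needed in Theorem \ref{thm:B} (Remark \ref{rem:five}). It also gives no bound on the primes excluded from Theorem \ref{thm:A}, so it does not settle the question for a prime that is fixed in advance.

\section*{Preliminaries}

Unless stated otherwise, the ground field is $\mb{C}$. A \emph{graded Lie algebra} will always mean a Lie algebra $L=\bigoplus_{n\geq1}L_n$ that is generated by the finite dimensional space $L_1$. Since $L_{n+1}=[L_1,L_n]$, a graded ideal has finite codimension if and only if it contains some $L_n$. Hence the union of a chain of graded ideals of infinite codimension again has infinite codimension, and Zorn's lemma applies to such ideals.

We write $(S)$ for the ideal generated by $S$, and $\ff(V)$ for the free Lie algebra on $V$, so that $\ff(V)_2=\Lambda^2V$. Every linear map $V\to\Lambda^2V$ extends uniquely to a derivation of $\ff(V)$ of degree one. When a family of derivations is given, an ideal preserved by all of them is called \emph{invariant}. A graded Lie algebra is \emph{prime} if $[I,J]\neq0$ for all nonzero graded ideals $I$ and $J$. We denote by $\fb$ the Lie algebra with basis $\mathbf{h},\mathbf{e}$ and bracket $[\mathbf{h},\mathbf{e}]=\mathbf{e}$.

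A property holds for a \emph{very general} point of a complex vector space if it holds outside a countable union of proper algebraic subsets. By Baire's theorem, countably many such properties can be satisfied at once.

\section{Subproduct systems of Lie type and their limits}\label{sec:limits}

Let $E$ be a Hilbert space of dimension $d$. By \cite[Chapter 12]{Shalit}, the formula $X(n)=E^{\otimes n}\ominus I_n$ gives a bijection between proper homogeneous ideals $I$ of the tensor algebra of $E$ and standard subproduct systems with $X(1)\subseteq E$. If $L$ is a graded Lie algebra with $L_1=E$, then its enveloping algebra is the quotient of the tensor algebra by such an ideal. We denote the corresponding subproduct system by $X_L$.

If $L=\ff(E)/(R)$ with $R\subseteq\Lambda^2E$, then $X_L$ is the maximal standard subproduct system with fibers $X(1)=E$ and $X(2)=R^\perp$. The maximal systems that arise this way are those in which $X(2)$ contains the symmetric tensors. For $R=\Lambda^2E$ one obtains the symmetric subproduct system.

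\begin{proposition}\label{prop:growth}
A graded Lie algebra $L$ is finite dimensional if and only if $\dim X_L(n)$ is bounded by a polynomial in $n$. If $d\geq3$ and $\dim R\leq d^2/4$, then $\ff(E)/(R)$ is infinite dimensional.
\end{proposition}

\begin{proof}
The first assertion follows from the Poincar\'e--Birkhoff--Witt formula
\[
\sum_{n\geq0}\dim X_L(n)\,s^n=\prod_{n\geq1}(1-s^n)^{-\dim L_n}.
\]
For the second, note that $1-ds+(\dim R)s^2\leq0$ at $s=2/d<1$. By the Golod--Shafarevich theorem \cite[Section 2.1]{Ershov} the above series diverges at this point, so its coefficients are not polynomially bounded.
\end{proof}

\begin{example}\label{expl:product}
Let $E=V\oplus W$ and $R=[V,W]$. Then $L=\ff(V)\times\ff(W)$, and
\[
X_L(n)\cong\bigoplus_{i+j=n}V^{\otimes i}\otimes W^{\otimes j}.
\]
This is the product system over $\mb{N}^2$ given by the flip $W\otimes V\to V\otimes W$, with its fibers collected by total degree. If $\dim V=\lceil d/2\rceil$ and $\dim W=\lfloor d/2\rfloor$, then $\dim R=\lfloor d^2/4\rfloor$.
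\end{example}

Put $\cO=\mb{C}[[t]]$ and $\mb{K}=\mb{C}((t))$. We regard a graded Lie algebra over $\mb{K}$ as a family that depends on a small parameter $t$.

\begin{definition}
Let $L$ be a graded Lie algebra over $\mb{K}$. Choose a basis of $L_1$, and let $\Gamma$ be the Lie $\cO$-subalgebra that it generates. The complex graded Lie algebra $\Gamma/t\Gamma$ is called the \emph{limit} of $L$ with respect to this basis.
\end{definition}

\begin{lemma}\label{lem:limit}
For all $n$, $\dim_{\mb{C}}(\Gamma/t\Gamma)_n=\dim_{\mb{K}}L_n$.
\end{lemma}

\begin{proof}
The $\cO$-module $\Gamma_n$ is finitely generated and torsion free, hence free, and it spans $L_n$ over $\mb{K}$.
\end{proof}

Thus the subproduct systems of all limits of $L$ have the same dimensions. Their structure depends on the basis, and we shall use this freedom by rescaling some of the generators.

\section{Prime quotients of Lie algebras with derivations}\label{sec:prime}

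In this section we reduce finite dimensionality to the absence of two kinds of quotient. Characteristic zero is used in both lemmas.

\begin{lemma}\label{lem:solvable}
An infinite dimensional solvable graded Lie algebra $L$ has a homomorphism onto $\fb$.
\end{lemma}

\begin{proof}
Dividing by a maximal graded ideal of infinite codimension, we may assume that every nonzero graded ideal has finite codimension. This applies to the last nonzero term of the derived series, so $M=\bigoplus_{n\geq N}L_n$ is abelian for some $N\geq2$. The image $\fn$ of $L$ in $\End(M)$ is then a finite dimensional graded Lie algebra.

Suppose that $[\fn,\fn]\neq0$, and let $c\neq0$ be a homogeneous element of $[\fn,\fn]$ of highest degree. It is central in $\fn$, so $cM$ is a nonzero graded ideal of $L$. Hence $M/cM$ is finite dimensional, and $M$ is finitely generated over the polynomial ring $\mb{C}[c]$. Its rank is positive, because $\dim M=\infty$. On the finite dimensional $\mb{C}(c)$-space $M\otimes_{\mb{C}[c]}\mb{C}(c)$, the operator $c$ is both a nonzero scalar and a sum of commutators. Taking traces gives a contradiction.

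Thus $\fn$ is abelian, and $M$ is a finitely generated graded module of infinite dimension over the symmetric algebra of $L_1$. Its support is not $\{0\}$. So there are a character $\chi\neq0$ of $L$ and a submodule $M'\subset M$ of codimension one such that $L$ acts on $M/M'=\mb{C}e$ by $\chi$.

In the finite dimensional algebra $\fg=L/M'$, pick an element on which $\chi$ equals $1$, and let $\fg_0$ be the generalized kernel of its adjoint action. This is a subalgebra, and $\fg=\fg_0\oplus\mb{C}e$ because $\fg/\mb{C}e$ is nilpotent. The map $a+\beta e\mapsto\chi(a)\mathbf{h}+\beta\mathbf{e}$, where $a\in\fg_0$ and $\beta\in\mb{C}$, is a homomorphism onto $\fb$.
\end{proof}

The point of the next lemma is that its conclusion concerns all graded ideals, and not only the invariant ones. It is an analogue of Dixmier's lemma on prime ideals and derivations \cite[3.3.2]{Dix}.

\begin{lemma}\label{lem:prime}
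Let $L$ be an infinite dimensional graded Lie algebra with a family of derivations of degree one. If $L$ has no homomorphism onto $\fb$, then the quotient of $L$ by some invariant graded ideal is infinite dimensional and prime.
\end{lemma}

\begin{proof}
Divide by a maximal invariant graded ideal of infinite codimension. Now every nonzero invariant graded ideal has finite codimension, and we shall show that $L$ is prime.

Let $I$ be a solvable graded ideal, and let $D$ be one of the derivations. Then $I+DI$ is a graded ideal. Let $\delta$ be a multilinear iterated commutator in $q=2^n$ variables that defines a vanishing term of the derived series of $I$. Apply $D^q$ to the identity $\delta(a_1,\ldots,a_q)=0$, where $a_i\in I$. Every term in which some $a_i$ is not differentiated lies in $I$, so
\[
q!\,\delta(Da_1,\ldots,Da_q)\in I .
\]
Hence $I+DI$ is solvable, and the sum of all solvable graded ideals is invariant. If this sum were nonzero, it would contain some $L_n$, and so would a single solvable graded ideal. Then $L$ would be solvable, contrary to Lemma \ref{lem:solvable}. So $L$ has no nonzero solvable graded ideals.

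Now let $J$ be a graded ideal whose centralizer $Z$ is nonzero. The graded ideal $J\cap Z$ is abelian, hence zero. For $a\in Z$ and $b\in J$ we get
\[
[Da,b]=-[a,Db]\in J\cap Z=0 .
\]
Thus $Z$ is invariant, and has finite codimension. It follows that $J$ is finite dimensional, hence nilpotent, hence zero.
\end{proof}

\section{Collapsing a free Lie algebra with $k-1$ derivations}\label{sec:collapse}

The goal of this section is the following theorem.

\begin{theorem}\label{thm:collapse}
Let $V$ be a vector space of dimension $k\geq16$. There exist a basis $x_1,\ldots,x_k$ of $V$, a scalar $\mu$, and derivations $D_1,\ldots,D_{k-1}$ of $\ff(V)$ of degree one, with the following properties.
\begin{enumerate}
\item $D_1x_1=D_1x_2=\mu[x_3,x_4]$ and $D_1x_3=D_1x_4=0$.
\item Put $\Delta=(\ad D_1)^3D_2$. Let $I$ be an invariant graded ideal that contains $[x_1,x_2]$. Assume that for some $\theta\in\ff(V)_4$,
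\begin{equation}\label{eq:inner}
\Delta x-[\theta,x]\in I\,\,,\,\, x\in V.
\end{equation}
Then $I$ has finite codimension.
\end{enumerate}
\end{theorem}

The relation $[x_1,x_2]=0$ will exclude prime quotients, and (\ref{eq:inner}) will exclude $\fb$. The first property is what will provide (\ref{eq:inner}) in Section \ref{sec:gluing} at no cost in relations.

\subsection{The derivations}

Put $h=\lfloor k/2\rfloor$ and $g=\lceil k/2\rceil$. Fix a basis $u_1,\ldots,u_g,v_1,\ldots,v_h$ of $V$, whose elements we call \emph{letters}. For $j\leq h$ we call $\{u_j,v_j\}$ the $j$th \emph{pair}, and we put $s_j=u_j+v_j$. If $k$ is odd we also put $v_{h+1}=s_h$, which is not a letter. Let
\[
w_i=[u_i,v_i]\,\,,\,\, 1\leq i\leq g .
\]

We define $k-1$ derivations $P_1,\ldots,P_h,Q_2,\ldots,Q_g$ by their values on the letters. The $P_j$ with $j>i$, together with all the $Q_j$, will be called the \emph{insertions of stage $i$}. They annihilate $v_i$ when $i\leq h$, and they act on $u_i$ by
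\begin{equation}\label{eq:insert}
\begin{aligned}
P_ju_i&=\lambda_i[v_j,u_i] &&(j>i),\\
Q_ju_i&=\lambda_i[u_j,u_i] &&(j>i),\\
Q_ju_i&=\lambda_i[s_{j-1},u_i] &&(j\leq i).
\end{aligned}
\end{equation}
Next, we set
\begin{equation}\label{eq:chain}
P_iu_i=P_iv_i=\mu w_{i+1}\quad(i<g),\qquad P_1u_2=P_1v_2=0 .
\end{equation}
The remaining values are arbitrary elements of $\Lambda^2V$, and we call them \emph{free}. They are the values of $P_j$ on the letters of index $i$, for $i\geq3$ and $j<i$, and also $P_hu_h$ and $P_hv_h$ when $k$ is even.

The scalars $\lambda_1,\ldots,\lambda_g,\mu$ and the free values are the coordinates of a vector space $\cP$ of \emph{parameters}, and the derivations depend linearly on the parameter. We shall prove Theorem \ref{thm:collapse} for a very general parameter, with
\[
(x_1,x_2,x_3,x_4)=(u_1,v_1,u_2,v_2),\qquad D_1=P_1,\qquad D_2=P_2,
\]
and with the other letters and derivations listed in any order. The first property is then part of (\ref{eq:chain}).

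\subsection{There are no prime quotients}

The insertions turn the relation $w_i=0$ into the statement that two ideals commute. In a prime quotient one of the two must vanish, and then $P_i$ produces the relation $w_{i+1}=0$.

\begin{lemma}\label{lem:insertion}
The following holds for a very general parameter. Let $1\leq i\leq g$, and let the set $K$ consist of one letter from each of the first $i-1$ pairs. Then every invariant ideal that contains $K$ and $w_i$ contains $[(u_i),(v_i)]$.
\end{lemma}

\begin{proof}
Fix $i$ and $K$. Let $I$ be the ideal generated by $K$ and by all elements $T_1\cdots T_nw_i$, where $n\geq0$ and the $T$'s are insertions of stage $i$. Let
\[
J=(K)+[(u_i),(v_i)] .
\]
It suffices to show that $I=J$.

An insertion of stage $i$ is also an insertion of every earlier stage, so it maps each letter $x$ of index at most $i$ into $(x)$. It therefore preserves $(K)$, $(K)+(u_i)$ and $(K)+(v_i)$. When $i=h+1$, we use here that $(K)+(s_h)=(K)+(u_h)+(v_h)$. Hence it preserves $J$, and $I\subseteq J$ for every parameter. The ideal $J$ does not depend on the parameter, while each homogeneous component $I_n$ is spanned by vectors that depend on it polynomially. So $I_n=J_n$ is a Zariski open condition for every $n$, and it is enough to find one parameter for which $I=J$.

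Take $\lambda_i=1$ and all other coordinates zero. The insertions of stage $i$ then annihilate all letters except $u_i$, and send $u_i$ to the elements $[e,u_i]$. Here $e$ runs over $s_1,\ldots,s_{i-1}$ and the letters of index greater than $i$. Together with $K$, $u_i$ and $v_i$, these vectors $e$ span $V$. We have
\[
T_1\cdots T_nw_i=\big[\ad(e_n)\cdots\ad(e_1)u_i\,,\,v_i\big].
\]
Thus in $\ff(V)/I$ the element $v_i$ centralizes the subalgebra $Z$ generated by all the $\ad(e_n)\cdots\ad(e_1)u_i$. This subalgebra is normalized by the $e$'s, by $u_i$ and by $v_i$, so it is an ideal. It contains $u_i$, and its centralizer is an ideal that contains $v_i$. Hence $J\subseteq I$.
\end{proof}

\begin{proposition}\label{prop:noprime}
The following holds for a very general parameter. If $I$ is an invariant graded ideal that contains $w_1$, and if $L=\ff(V)/I$ is prime, then $L$ is finite dimensional.
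\end{proposition}

\begin{proof}
We may assume that $\mu\neq0$ and that Lemma \ref{lem:insertion} applies. Suppose that $w_i$ and one letter from each earlier pair vanish in $L$, as is the case for $i=1$. By the lemma and by primeness, $u_i=0$ or $v_i=0$ in $L$. If $i<g$, then applying $P_i$ to the vanishing letter gives $w_{i+1}=0$, and we may continue.

After stage $g$ we have a set $K\subset I$ of $g$ letters. It contains one letter from each pair. If $k$ is odd, it contains in addition either $u_{h+1}$ or the second letter of the $h$th pair. In all cases $V'=V/\operatorname{span}K$ has dimension $h$.

All free values on letters of $K$ belong to $I$. One letter from each of the pairs $3,\ldots,h$ carries altogether
\[
\sum_{i=3}^h(i-1)=\binom h2-1
\]
free values of the form $P_jx$ with $j$ smaller than the index of $x$. There is at least one more: a value of $P_h$ if $k$ is even, and a value on the additional letter if $k$ is odd. Since $\dim\Lambda^2V'=\binom h2$, these free values span $\Lambda^2V'$ for all parameters outside a proper algebraic subset. There are finitely many possibilities for $K$, so we may assume this for all of them. Then $L_2=0$.
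\end{proof}

\subsection{There are no homomorphisms onto $\fb$}

We linearize the problem by means of a Fox derivative, as is done in the theory of resonance varieties. For $0\neq\chi\in V^*$, extend $\chi$ to a character of $\ff(V)$. Let $\mb{C}\mathbf{h}\ltimes V$ be the Lie algebra in which $V$ is abelian and $\mathbf{h}$ acts on it as the identity. The map $x\mapsto\chi(x)\mathbf{h}+x$ extends to a homomorphism from $\ff(V)$ to this algebra, which we write as $f\mapsto\chi(f)\mathbf{h}+\partial_\chi f$. Thus
\begin{equation}\label{eq:fox}
\partial_\chi x=x\quad(x\in V),\qquad
\partial_\chi[f,f']=\chi(f)\partial_\chi f'-\chi(f')\partial_\chi f .
\end{equation}
Note that $\chi\circ\partial_\chi=\chi$, and that $\partial_\chi$ maps $\Lambda^2V$ onto $\ker\chi$.

For a derivation $D$ of degree one, define $D^\chi:V\to\ker\chi$ by $D^\chi x=\partial_\chi(Dx)$. Since $\chi\circ D=0$, equation (\ref{eq:fox}) and induction on the degree give
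\begin{equation}\label{eq:intertwine}
\partial_\chi\circ D=D^\chi\circ\partial_\chi .
\end{equation}
In particular $\partial_\chi(\Delta x)=\Delta^\chi x$ for $x\in V$, where $\Delta^\chi=(\ad P_1^\chi)^3P_2^\chi$.

Let $V^-$ be the span of the first three pairs, and let $V^+$ be the span of the other $k-6$ letters. All values of $P_1$, $P_2$ and $P_3$ on $V^+$ are free.

\begin{lemma}\label{lem:invariant}
The following holds for a very general parameter. For every $\chi\neq0$, every proper subspace $U$ of $\ker\chi$ that is invariant under $P_1^\chi$, $P_2^\chi$ and $P_3^\chi$ is contained in $V^-$.
\end{lemma}

\begin{proof}
Consider the pairs $([\chi],U)$ with $[\chi]\in\mb{P}(V^*)$, $U\subsetneq\ker\chi$ and $U\not\subseteq V^-$, for which the numbers
\[
j=\dim(U\cap V^-),\qquad a=\dim U-j,\qquad c=k-1-\dim U
\]
are fixed. Then $a,c\geq1$ and $a+c=k-1-j$. Choosing first $U\cap V^-$, then $[\chi]$ and then $U$, we see that these pairs form a variety of dimension at most $j(6-j)+(a+c)+ac$.

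Fix such a pair. By varying the free values of $P_1$ on $V^+$, we can add to the induced map $U\to\ker\chi/U$ any linear map that vanishes on $U\cap V^-$. The same holds independently for $P_2$ and $P_3$. Hence the parameters for which $U$ is invariant form a linear subspace of $\cP$ of codimension at least $3ac$.

It remains to compare the two numbers. Since $ac\geq a+c-1$ and $j(7-j)\leq12$,
\[
3ac-\big(j(6-j)+a+c+ac\big)\geq k-3-j(7-j)\geq k-15>0 .
\]
So the union of these linear subspaces lies in a proper algebraic subset of $\cP$.
\end{proof}

\begin{lemma}\label{lem:matrices}
For $l\geq6$, the set $\{(A,B)\in M_l(\mb{C})^2:(\ad A)^3B=0\}$ has codimension at least $2l-2$.
\end{lemma}

\begin{proof}
We split the set according to the type of $A$. If $A$ has at least two eigenvalues, with multiplicities $l_i$, then $(\ad A)^3$ has rank at least $l^2-\sum l_i^2\geq2l-2$.

Otherwise $A$ is the sum of a scalar and a nilpotent matrix $S$, and such $A$ form a set of codimension $l-1$. If $S^3x\neq0$ for some $x$, then $x,Sx,S^2x,S^3x$ are independent. For $B$ vanishing on the first three of these vectors we have $((\ad A)^3B)x=-BS^3x$, which is arbitrary. So $(\ad A)^3$ has rank at least $l$, and this part has codimension at least $2l-1$.

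Finally, the matrices with $S^3=0$ form finitely many conjugacy classes. The codimension of each is $l_1^2+l_2^2+l_3^2\geq l^2/3$, where $l_i=\dim\ker S^i/\ker S^{i-1}$. This part has codimension at least $l^2/3-1\geq2l-2$.
\end{proof}

\begin{lemma}\label{lem:Delta}
For a very general parameter, $\Delta^\chi(\ker\chi)\not\subseteq V^-$ for all $\chi\neq0$.
\end{lemma}

\begin{proof}
Let $Z_\chi\subseteq\cP$ be the set of parameters for which $\Delta^\chi(\ker\chi)\subseteq V^-$. It depends only on $[\chi]$, which ranges over a projective space of dimension $k-1$. So it suffices to show that each $Z_\chi$ has codimension at least $k$.

Put $l=k-7$. Choose an $l$-dimensional subspace $V^\circ\subseteq V^+\cap\ker\chi$, a projection $\pi$ of $V$ onto $V^\circ$ that annihilates $V^-$, and a vector $x_0$ with $\chi(x_0)=1$. For $A,B\in\End(V^\circ)$, consider the parameter given by
\[
P_1x=[x_0,A\pi x],\qquad P_2x=[x_0,B\pi x]\,\,,\,\, x\in V^+,
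\]
with all other coordinates zero. Then $P_1^\chi=A\pi$ and $P_2^\chi=B\pi$. Since $V^\circ\cap V^-=0$, this parameter lies in $Z_\chi$ if and only if $(\ad A)^3B=0$.

By Lemma \ref{lem:matrices}, we have found a linear subspace of $\cP$ that meets $Z_\chi$ in a subset of codimension at least $2l-2=2k-16\geq k$. Now $Z_\chi$ is a closed cone, so each of its irreducible components contains $0$ and meets this subspace. By the affine dimension theorem, each component has codimension at least $k$ in $\cP$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{thm:collapse}]
Fix a parameter for which Proposition \ref{prop:noprime} and Lemmas \ref{lem:invariant} and \ref{lem:Delta} hold, and let $I$ be as in the theorem. By Lemma \ref{lem:prime} and Proposition \ref{prop:noprime}, it suffices to show that $\ff(V)/I$ has no homomorphism onto $\fb$.

Such a homomorphism would be induced by a map
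\[
f\mapsto\chi(f)\mathbf{h}+\psi(\partial_\chi f)\mathbf{e},
\]
with $\chi,\psi\in V^*$ linearly independent. The space $U=\partial_\chi(I)$ then lies in $\ker\chi\cap\ker\psi$, so it is a proper subspace of $\ker\chi$. By (\ref{eq:intertwine}) it is invariant under all the $P_j^\chi$, whence $U\subseteq V^-$ by Lemma \ref{lem:invariant}. For $x\in\ker\chi$ we have $\partial_\chi[\theta,x]=0$ by (\ref{eq:fox}). Applying $\partial_\chi$ to (\ref{eq:inner}) we obtain $\Delta^\chi x\in U\subseteq V^-$, which contradicts Lemma \ref{lem:Delta}.
\end{proof}

\section{Two commuting free Lie algebras and one more relation}\label{sec:gluing}

We now deform Example \ref{expl:product}. Let $d\geq32$, and put $k=\lceil d/2\rceil$ and $m=\lfloor d/2\rfloor$.

Apply Theorem \ref{thm:collapse} to a space $V$ of dimension $k$, obtaining a basis $x_1,\ldots,x_k$. Since $m\geq k-1$, we may append zeros to the list of derivations and denote it by $D_1,\ldots,D_m$. Apply the theorem also to a space $W$ of dimension $m$, obtaining a basis $y_1,\ldots,y_m$ and, after appending zeros, derivations $D'_1,\ldots,D'_k$ of $\ff(W)$.

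\begin{theorem}\label{thm:example}
Let $L$ be the Lie algebra over $\mb{K}=\mb{C}((t))$ with generators $x_1,\ldots,x_k$, $y_1,\ldots,y_m$ and the $km+1=\lfloor d^2/4\rfloor+1$ relations
\begin{align}
[y_b,x_a]&=t\,(D_bx_a-D'_ay_b)\,\,,\,\, 1\leq a\leq k,\ 1\leq b\leq m,\label{eq:rel1}\\
[x_1,x_2]&=-[y_1,y_2].\label{eq:rel2}
\end{align}
Then $L$ is finite dimensional.
\end{theorem}

\begin{proof}
The presentation is symmetric in $V$ and $W$. We use three limits of $L$: one adapted to $V$, its mirror image, and one in which both sides have the same scale.

\medskip
\noindent{\bf Step 1: A limit in which $W$ acts on $\ff(V)$ by derivations.}

Put $z_b=y_b/t$. Let $\Gamma$ be the $\cO$-subalgebra generated by the $x$'s and the $z$'s. Let $A\subseteq\Gamma$ be the $\cO$-subalgebra generated by the $x$'s, and let $J$ be the ideal of $\Gamma$ that they generate. Since $D'_ay_b$ is quadratic in the $y$'s, the relations give
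\begin{equation}\label{eq:rescaled}
[z_b,x_a]\equiv D_bx_a \mod t^2\Gamma,\qquad [x_1,x_2]=-t^2[z_1,z_2].
\end{equation}
Thus $A+t^2\Gamma$ is normalized by the generators of $\Gamma$, and therefore
\begin{equation}\label{eq:J}
J\subseteq A+t^2\Gamma .
\end{equation}
Let $\sigma:\ff(V)\to\Gamma/t\Gamma$ be the natural homomorphism, and let $I=\ker\sigma$. By (\ref{eq:rescaled}),
\begin{equation}\label{eq:sigma}
\sigma(D_bf)=[z_b,\sigma(f)]\,\,,\,\, f\in\ff(V).
\end{equation}
So $I$ is an invariant graded ideal, and it contains $[x_1,x_2]$.

\medskip
\noindent{\bf Step 2: A hidden relation.}

Put $\delta=\ad z_1$ and $f=\mu[x_3,x_4]\in J$. We compute $\delta^2[x_1,x_2]$ in two ways. By (\ref{eq:rescaled}) and the first property in Theorem \ref{thm:collapse},
\[
\delta x_1\equiv\delta x_2\equiv f,\qquad \delta x_3\equiv\delta x_4\equiv0 \mod t^2\Gamma .
\]
It follows that
\[
\delta[x_1,x_2]\equiv[f,x_2-x_1]\mod t^2J,\qquad \delta f\in t^2J,\qquad \delta(x_2-x_1)\in t^2\Gamma .
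\]
Hence $\delta^2[x_1,x_2]\in t^2J$. On the other hand, $\delta^2[x_1,x_2]=-t^2\delta^3z_2$. As $L$ is a vector space over $\mb{K}$, we may cancel $t^2$ and conclude that $\delta^3z_2\in J$.

By (\ref{eq:J}), the image of $(\ad z_1)^3z_2$ in $\Gamma/t\Gamma$ equals $\sigma(\theta)$ for some $\theta\in\ff(V)_4$. Together with (\ref{eq:sigma}), this gives (\ref{eq:inner}). By Theorem \ref{thm:collapse} the ideal $I$ has finite codimension. That is, for some $n$,
\begin{equation}\label{eq:An}
A_n\subseteq t\Gamma .
\end{equation}

\medskip
\noindent{\bf Step 3: The symmetric limit.}

Let $\Omega$ be the $\cO$-subalgebra generated by the $x$'s and the $y$'s. Then $t^j\Gamma_j\subseteq\Omega_j$ for all $j$. By (\ref{eq:J}), $[x_a,\Gamma]\subseteq A+t^2\Gamma$, and iterating gives
\[
\ad(x_{a_1})\cdots\ad(x_{a_n})\,\Gamma_n\subseteq A_{2n}+t^{2n}\Gamma_{2n}\subseteq\Omega_{2n}.
\]
The module $A_{2n}$ is spanned by such $n$-fold brackets with elements of $A_n$. So (\ref{eq:An}) implies that $A_{2n}\subseteq t\Omega$. In other words, the $x$'s generate a finite dimensional subalgebra of $\Omega/t\Omega$. By symmetry, so do the $y$'s.

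By (\ref{eq:rel1}) these two subalgebras commute, so their sum is all of $\Omega/t\Omega$. This limit is therefore finite dimensional, and by Lemma \ref{lem:limit} so is $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Choose $N\geq2$ with $L_N=0$, where $L$ is the algebra of Theorem \ref{thm:example}. For any $\rho$ over any field, $L(\rho)_N=0$ if and only if the elements $\ad(x_{i_1})\cdots\ad(x_{i_{N-2}})\rho_j$ span the component of degree $N$ of the free Lie algebra. Write them in a Hall basis. This gives a matrix whose entries are integer linear forms in the coefficients of $\rho$, and the condition is that some minor of full size is nonzero. Let $\Pi$ be such a minor that does not vanish at the relations (\ref{eq:rel1})--(\ref{eq:rel2}).
\end{proof}

Adding relations preserves finite dimensionality. So, in view of Proposition \ref{prop:growth}, we have the following statement about subproduct systems.

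\begin{corollary}
Let $d\geq32$ and $0\leq r\leq\binom d2$. Consider the maximal standard subproduct systems with prescribed fibers $X(1)=\mb{C}^d$ and $X(2)$, where $X(2)$ has codimension $r$ and contains the symmetric tensors. If $r>d^2/4$, then $\dim X(n)$ is polynomially bounded for generic $X(2)$. If $r\leq d^2/4$, this happens for no choice of $X(2)$.
\end{corollary}

\begin{remark}\label{rem:five}
Theorem \ref{thm:B} fails for $d=5$. Write $\mathfrak{sl}_3=\fg_0\oplus\fg_1$, where $\fg_0$ consists of the skew-symmetric matrices and $\fg_1$ of the symmetric ones. The graded Lie algebra $\bigoplus_{n\geq1}\fg_{n\bmod2}\,s^n$ has dimensions $5,3,5,3,\ldots$, so it satisfies a seven dimensional space of quadratic relations. The $GL_5$-orbit of this subspace is open in the Grassmannian; this is the prehomogeneous space $\Lambda^2\mb{C}^5\otimes\mb{C}^3$ of Sato and Kimura \cite{SK}. Since finite dimensionality is an open condition, no seven quadratic relations on five generators define a finite dimensional complex Lie algebra.
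\end{remark}

\section{From Lie algebras to finite $p$-groups}\label{sec:groups}

Lifting the relations of a nilpotent Lie algebra to a free pro-$p$ group gives a $p$-adic analytic group, which may be infinite. We shall see that almost every lift is finite. Our reference for analytic groups is \cite{DDMS}.

\begin{lemma}\label{lem:countable}
For every prime $p$ there is a countable family of infinite pro-$p$ groups such that every infinite $p$-adic analytic pro-$p$ group maps onto one of them.
\end{lemma}

\begin{proof}
Let $G$ be such a group, and let $\fg\neq0$ be its Lie algebra over $\mb{Q}_p$.

Suppose that $\fg$ is not solvable, and let $\fs$ be its quotient by the radical. The adjoint action maps $G$ onto a compact subgroup of $\Aut(\fs)$. This subgroup is infinite and open, because all derivations of $\fs$ are inner. There are finitely many semisimple Lie algebras over $\mb{Q}_p$ in each dimension \cite[III.4]{Serre}. Each $\Aut(\fs)$ is second countable, so it has only countably many compact open subgroups.

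Suppose that $\fg$ is solvable. Then $\fg\neq[\fg,\fg]$, so an open normal uniform subgroup $H$ has infinite abelianization. Dividing $G$ by the preimage of the torsion subgroup of $H^{\rm ab}$, we get a group with an open normal subgroup $\mb{Z}_p^e$, $e\geq1$. There are countably many groups of this form. Indeed, a finite group has finitely many representations over $\mb{Q}_p$ in each dimension, each of these contains countably many invariant lattices, and each lattice has finite second cohomology.
\end{proof}

Let $F$ be the free pro-$p$ group of rank $d$. For $\omega=(\omega_1,\ldots,\omega_r)\in F^r$, let $G_\omega$ be the quotient of $F$ by the closed normal subgroup generated by the $\omega_j$. The next lemma uses the counting of surjections that is familiar from the study of random presentations \cite{Boston,DT}.

\begin{lemma}\label{lem:null}
If $r>d$, then the set of $\omega\in F^r$ for which $G_\omega$ is infinite and $p$-adic analytic has Haar measure zero.
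\end{lemma}

\begin{proof}
By Lemma \ref{lem:countable}, it suffices to show that the $\omega$ for which $G_\omega$ maps onto a fixed infinite pro-$p$ group $H$ form a null set. Let $Q$ be a finite quotient of $H$. There are at most $|Q|^d$ surjections $F\to Q$, and each annihilates all the $\omega_j$ with probability $|Q|^{-r}$. So our set lies in a set of measure at most $|Q|^{d-r}$, and $|Q|$ can be made arbitrarily large.
\end{proof}

\begin{theorem}\label{thm:random}
For every $d\geq32$ there is a constant $C_d$ with the following property. Let $p$ be a prime, and choose $\omega_1,\ldots,\omega_r$ independently according to Haar measure on the Frattini subgroup of $F$. If $r\leq d^2/4$, then $G_\omega$ is infinite. If $r>d^2/4$, then $G_\omega$ is finite with probability at least $1-C_d/p$.
\end{theorem}

\begin{proof}
The first assertion is the Golod--Shafarevich inequality. For the second we may assume that $r=\lfloor d^2/4\rfloor+1$. Let $N$ and $\Pi$ be as in Theorem \ref{thm:B}. Take $C_d$ larger than $2$, than $\deg\Pi$, and than every prime that divides all the coefficients of $\Pi$. There is nothing to prove unless $p>C_d$.

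Denote the Zassenhaus filtration of a pro-$p$ group $G$ by $G_{(n)}$. Then $F_{(2)}$ is the Frattini subgroup of $F$, and $F_{(2)}/F_{(3)}=\Lambda^2\mb{F}_p^d$ because $p$ is odd. The images $\rho_j$ of the $\omega_j$ in this space are independent and uniformly distributed. Since $\Pi$ is nonzero modulo $p$, the Schwartz--Zippel bound shows that $\Pi(\rho)\neq0$ with probability at least $1-C_d/p$.

Assume that $\Pi(\rho)\neq0$, and put $G=G_\omega$. The restricted Lie algebra $\bigoplus_nG_{(n)}/G_{(n+1)}$ is generated in degree one. Its ordinary Lie subalgebra generated in degree one is a quotient of $L(\rho)$, so it vanishes in degrees $n\geq N$. The whole algebra is spanned by the $p^i$th powers, $i\geq0$, of homogeneous elements of this subalgebra. Hence $G_{(n)}=G_{(n+1)}$ for every $n\geq N$ that is prime to $p$.

By Lazard's criterion \cite[Theorem 11.4]{DDMS}, a finitely generated pro-$p$ group with $G_{(n)}=G_{(n+1)}$ for some $n$ has finite rank, and is therefore $p$-adic analytic. Since $r>d$, Lemma \ref{lem:null} shows that $G_\omega$ is finite for almost every $\omega$ with $\Pi(\rho)\neq0$.
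\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $p>C_d$ and $r=\lfloor d^2/4\rfloor+1$. Theorem \ref{thm:random} provides $r$ relators in the Frattini subgroup of $F$ that define a finite group $G$. Then $d(G)=d$ and $r(G)\leq r$, and the Golod--Shafarevich inequality gives $r(G)=r$.
\end{proof}

\end{document}
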